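# W\*-SUPERRIGID GROUPS WHOSE FACTORS HAVE PROPERTY GAMMA

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** We construct a continuum of ICC groups $G$, infinitely many of them finitely generated, such that $L(G)$ has property Gamma and yet determines $G$ among all countable groups. They are semidirect products of a $\mathbb Z^2$-module of Ledrappier type with an extension of $\mathbb Z^2$ by a property (T) group.

## §0. Introduction

A countable group $G$ is *W\*-superrigid* if every countable group $K$ with $L(K)\cong L(G)$ is isomorphic to $G$. If $G$ is infinite and ICC, then $L(G)$ is a II$_1$ factor. Such a factor has *property Gamma* if it contains a sequence of trace zero unitaries that asymptotically commutes with every element. Otherwise it is *full*.

All infinite amenable ICC groups have the same factor ([Co76]). The first W\*-superrigid groups were found by Ioana, Popa and Vaes ([IPV13]). Later examples include left-right wreath products ([BV14]), amalgams ([CI18]) and property (T) groups ([CIOS23]). All the ICC examples that we know of have full factors.

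Central sequences tend to destroy superrigidity. If $L(G)$ is McDuff, then $L(G\times C)\cong L(G)$ for every amenable ICC group $C$. One can then hope to recover $G$ only up to such a direct factor, as is done in [AMCOS25]. Groups with infinite center have also been treated ([CFT24], [DV25], [CFOT25]), but their algebras are not factors. This leaves the question of whether a W\*-superrigid ICC group can have a factor with property Gamma. We show that it can.

For a prime $p$, put $A_p=\mathbb F_p[x,x^{-1},(1+x)^{-1}]$. Let $(i,j)\in\mathbb Z^2$ act on $A_p$ as multiplication by $x^i(1+x)^j$. For $p=2$, the dual action is Ledrappier's example ([Le78]).

**Theorem.** *There is a finitely generated group $H$ with a surjective homomorphism $\pi:H\to\mathbb Z^2$ for which the following holds. Given a non-empty set $S$ of primes, let $H$ act on $A_S=\bigoplus_{p\in S}A_p$ through $\pi$, and put $G_S=A_S\rtimes H$.*

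*Then $G_S$ is ICC and W\*-superrigid, and $L(G_S)$ has property Gamma. The groups $G_S$ are pairwise non-isomorphic, and $G_S$ is finitely generated when $S$ is finite.*

The construction follows an idea of Ioana ([Io09]). He formed the diagonal product of a rigid action with an action of an amenable quotient. He showed that its orbit equivalence class retains information about the amenable action, and read off that information by entropy. We apply this principle to group factors. The rigid part is $W=\ker\pi$, a W\*-superrigid property (T) group from [CIOS23]. The amenable part is the action $\mathbb Z^2\curvearrowright\widehat{A_S}$, which supplies the central sequences.

The proof has two parts. First, for any mixing $\mathbb Z^2$-module $A$, we determine all groups $K$ with $L(K)\cong L(A\rtimes H)$ (Theorem 4.1). They arise by replacing $A$ with a module whose dual action is measurably isomorphic, and allowing a non-split extension by $\mathbb Z^2$. We locate the abelian part of $K$ by comultiplication, in the manner of [IPV13], [Io12], [CSS16] and [DHI19], using the solidity result of Section 2. The homomorphism $K\to\mathbb Z^2$ then comes from the $L(W)$-bimodule structure of the factor. The closest earlier result is that of Chifan, Fernández Quero and Tan ([CFT24]), who treat direct products of an abelian group with certain property (T) groups.

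Second, we replace entropy by isomorphism rigidity. The measurable action $\mathbb Z^2\curvearrowright\widehat{A_S}$ determines the module $A_S$ (Section 3), and every extension of $\mathbb Z^2$ by $A_S$ splits.

## §1. Preliminaries

All groups are countable. We put $\Lambda=\mathbb Z^2$.

**1.1 Groups.** For $\Sigma\le K$, let $vC_K(\Sigma)$ be the group of elements of $K$ with finite $\Sigma$-conjugacy class, and put $FC(K)=vC_K(K)$. Recall that $L(\Sigma)'\cap L(K)\subset L(vC_K(\Sigma))$. An ICC group has no non-trivial finite normal subgroup. We also use the following facts.

- If the center of a group has finite index, then its commutator subgroup is finite (Schur).
- If $L(\Theta)$ is of type I, then $\Theta$ is virtually abelian ([Ka69]).
- A central extension of a property (T) group has property (T), provided its abelianization is finite (Serre; see [BHV08, Theorem 1.7.11]).
- A group without property (T) has a unitary representation with almost invariant vectors and no non-zero finite dimensional subrepresentation ([BeV93]).

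**1.2 Intertwining.** Let $M$ be a II$_1$ factor, and let $P\subset M$ and $Q\subset qMq$ be von Neumann subalgebras. Put
$$\mathcal I(P,Q)=\{x\in Mq\mid Px\subset x_1Q+\dots+x_nQ\text{ for some }x_1,\dots,x_n\in Mq\}.$$
Popa's relation $P\prec Q$ ([Po06a]) holds if and only if $\mathcal I(P,Q)\ne0$. Equivalently, $L^2(M)q$ contains a non-zero $P$-$Q$-bimodule of finite right dimension. We write $P\ll Q$ if $\mathcal I(P,Q)$ is dense in $L^2(M)q$. The following facts are standard.

(a) $\mathcal I(P,Q)\,\mathcal I(Q,R)\subset\mathcal I(P,R)$. In particular, $\ll$ is transitive.

(b) $\mathcal I(P,Q)$ is invariant under the normalizer of $P$ on the left, and under that of $Q$ on the right. If $Q$ is regular in $M$, its closure is therefore $zL^2(M)$, where $z\in P'\cap M$ is a projection commuting with the normalizer of $P$, and $P(1-z)\not\prec Q$. If $P$ and $Q$ are both regular, then $P\prec Q$ implies $P\ll Q$.

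(c) Let $M=L(K)$, with canonical unitaries $v_k$, and let $\Theta,\Theta'\le K$. Elements of $\mathcal I(L(\Theta),L(\Theta'))$ are supported on those $k$ with $[\Theta:\Theta\cap k\Theta'k^{-1}]<\infty$. For each such $k$, this space contains $v_k$.

(d) If $P\prec Q$, then $Q'\cap qMq\prec P'\cap M$ ([Va08, Lemma 3.5]).

(e) Let $M=L(G)$ and let $G_1,G_2$ be normal in $G$. If $P\ll L(G_1)$ and $P\ll L(G_2)$, then $P\prec L(G_1\cap G_2)$ (see [DHI19, Lemma 2.8]).

(f) Let $M=L(K)$, let $P\subset M$ be the von Neumann algebra of a property (T) group, and assume $P\prec L(\Sigma)$ for some $\Sigma\le K$. If $\Sigma_0$ is normal in $\Sigma$ with amenable quotient, then $P\prec L(\Sigma_0)$. If $\Sigma$ is an increasing union of subgroups $\Sigma_n$, then $P\prec L(\Sigma_n)$ for some $n$. Both statements follow from uniform convergence of multipliers on the unit ball of a rigid subalgebra ([CJ85], [Po06]).

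**1.2.1 Lemma.** *Suppose that $P_1,P_2\subset M$ commute, $P_1\prec Q$ and $P_2\ll Q$. Then $P_1\vee P_2\prec Q$.*

*Proof.* We work in the commutant of the right action of $Q$ on $L^2(M)q$, with its trace Tr. It contains a non-zero projection $e$ of finite trace that commutes with $P_1$. Since $P_2\ll Q$, it also contains a projection $f$ of finite trace that commutes with $P_2$ and satisfies $\mathrm{Tr}(ef)>0$.

For $u\in\mathcal U(P_2)$ we have $\mathrm{Tr}(ueu^*f)=\mathrm{Tr}(ef)$. So the element of minimal norm in the $L^2$-closed convex hull of the $ueu^*$ is non-zero. It commutes with $P_1$ and $P_2$, and one of its spectral projections gives the required bimodule. $\square$

**1.2.2 Lemma.** *Let $M=L(K)$, let $Q\subset M$ be regular, and let $\Theta\le K$. If $Q\prec L(\Theta)$ and $L(\Theta)\ll Q$, then $K$ commensurates $\Theta$ and $Q\ll L(\Theta)$.*

*Proof.* Put $K^+=\{k\mid[\Theta:\Theta\cap k\Theta k^{-1}]<\infty\}$, and take $0\ne y\in\mathcal I(Q,L(\Theta))$. By (a) and (c), $\mathcal I(L(\Theta),Q)\,y\subset\ell^2(K^+)$. By density, $v_ky\in\ell^2(K^+)$ for all $k\in K$. This forces $K^+=K$.

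By (a), (b) and (c), the closure of $\mathcal I(Q,L(\Theta))$ is now a non-zero $M$-$M$-bimodule. Hence it equals $L^2(M)$. $\square$

We will also use the following form of the ultrapower technique of [Io12].

**1.2.3 Theorem** [DHI19, Theorem 4.1]. *Let $K$ be ICC, let $M=L(K)$, and define $\Delta:M\to M\bar\otimes M$ by $\Delta(v_k)=v_k\otimes v_k$. Suppose that $P,Q\subset M$ satisfy $\Delta(P)\prec M\bar\otimes Q$. Then there are decreasing subgroups $\Theta_n\le K$ such that $P\prec L(\Theta_n)$ for all $n$ and $Q'\cap M\prec L(\bigcup_nC_K(\Theta_n))$.*

**1.3 The group $H$.** Following [CIOS23], a group is a *wreath-like product* of $C$ and $\Gamma\curvearrowright I$ if it is an extension of $\Gamma$ by $\bigoplus_{i\in I}C$ in which conjugation permutes the summands according to the action on $I$.

**1.3.1 Theorem** [CIOS23, Theorem 1.3]. *Let $W$ be a property (T) wreath-like product of a non-trivial abelian group and $\Gamma\curvearrowright I$. Assume that $\Gamma$ is a non-trivial ICC subgroup of a hyperbolic group and that the action has amenable stabilizers.*

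*If $\theta:L(W)^t\to L(K)$ is an isomorphism for some group $K$ and some $t>0$, then $t=1$. Moreover, up to an inner automorphism and a character of $W$, the map $\theta$ is induced by a group isomorphism $W\to K$.*

Choose a perfect, torsion-free, non-elementary hyperbolic group with property (T). One can take a common quotient ([Ol93]) of a torsion-free cocompact lattice in Sp$(2,1)$ and the fundamental group of a hyperbolic homology 3-sphere. The Rips construction of [BeO08] gives a torsion-free hyperbolic group $H^0$ and a surjection $H^0\to\Lambda$ whose kernel $W^0$ is a quotient of the chosen group.

Take $e\ne h\in W^0$ which is not a proper power in $H^0$. This is possible because $\Lambda$ is torsion-free. Let $L$ be the normal closure of $h^n$ in $H^0$. By [CIOS23, Theorem 1.2], for a suitable $n$ the group $\bar H=H^0/L$ is ICC and hyperbolic, and
$$H=H^0/[L,L]$$
is a wreath-like product of $\mathbb Z$ and a transitive action $\bar H\curvearrowright I$ with finite stabilizers.

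Let $\Omega=L/[L,L]=\bigoplus_I\mathbb Z$ be its base. Let $\pi:H\to\Lambda$ be the induced surjection. Its kernel $W$ is perfect and has property (T).

The image $\bar W$ of $W$ in $\bar H$ is an infinite normal subgroup, so it is non-elementary. Hence $vC_{\bar H}(\bar W)$ is a finite normal subgroup of $\bar H$, and is therefore trivial. In particular, Theorem 1.3.1 applies to $W$. Since $\bar W$ has infinite orbits on $I$, we also get
$$vC_H(W)=\{e\}.\tag{1.a}$$

## §2. Relative solidity

This section adapts arguments of Ozawa ([Oz04], [Oz06]; see [BrO08, Chapter 15]).

**2.1 Definition.** Let $\Gamma$ be an exact group with normal subgroups $\Gamma_1,\dots,\Gamma_r$. A subset of $\Gamma$ is *small* if it is covered by finitely many cosets of these subgroups. We call $\Gamma$ *bi-exact relative to* $\Gamma_1,\dots,\Gamma_r$ if, for every finite $E\subset\Gamma$ and $\varepsilon>0$, there is a map $\mu:\Gamma\to\mathrm{Prob}(\Gamma)$ such that
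$$\|\mu(sxt)-s\mu(x)\|_1\le\varepsilon$$
for all $s,t\in E$ and all $x$ outside a small set.

**2.2 Lemma.** *Let $A$ be a $\Lambda$-module and $G=A\rtimes H$. Then $G$ is bi-exact relative to $A$, and $G\times G$ is bi-exact relative to $A\times G$ and $G\times A$.*

*Proof.* Fix a finite generating set of $H$, and let $|\cdot|$ be the resulting word length on $\bar H$. Since $\bar H$ is hyperbolic, there is $\zeta_1:\bar H\to\mathrm{Prob}(\bar H)$ with $\|\zeta_1(sqt)-s\zeta_1(q)\|_1\to0$ as $q\to\infty$, for all $s,t\in\bar H$.

View each $i\in I$ as a finite coset in $\bar H$. Let $m_i$ be the uniform probability measure on it, and let $|i|$ be its distance to $e$. For $\omega\in\Omega$, put
$$\zeta_2(\omega)=\sum_{i\in\operatorname{supp}\omega}(|i|+|\omega_i|)\,m_i.$$
For $g\in H$ with image $\bar g$, and for $c\in\Omega$, we have
$$\|\zeta_2(g\omega g^{-1})-\bar g\zeta_2(\omega)\|_1\le|\bar g|\,|\operatorname{supp}\omega|,\qquad\|\zeta_2(\omega c)-\zeta_2(\omega)\|_1\le\|\zeta_2(c)\|_1.$$
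Moreover, $\|\zeta_2(\omega)\|_1\to\infty$ and $|\operatorname{supp}\omega|=o(\|\zeta_2(\omega)\|_1)$ as $\omega\to\infty$.

For $q\in\bar H$, let $\tilde q\in H$ be the value of a geodesic word for $q$. Write $h\in H$ as $h=\omega\tilde q$ and put
$$\zeta(h)=\zeta_2(\omega)+|q|^3\zeta_1(q).$$
Fix $g,g'\in H$ and let $q'=\bar gq\bar g'$. Then $ghg'=(g\omega g^{-1})\,c\,\widetilde{q'}$, where $c=g\tilde qg'(\widetilde{q'})^{-1}\in\Omega$.

The element $c$ is given by a word of length $O(1+|q|)$ that is trivial in $\bar H$. By the linear isoperimetric inequality, this word is a product of $O(1+|q|)$ conjugates of defining relators of $\bar H$, with conjugating words of length $O(1+|q|)$. Hence $\|\zeta_2(c)\|_1=O(1+|q|^2)$. Together these estimates give
$$\|\zeta(ghg')-\bar g\zeta(h)\|_1=o(\|\zeta(h)\|_1)\quad\text{as }h\to\infty.$$

The kernel of $G\to\bar H$ is amenable and $\bar H$ is exact. So $G$ acts amenably on $\beta\bar H$ ([BrO08, Proposition 5.1.11]), and in particular $G$ is exact. Thus there are maps $\eta:\bar H\to\mathrm{Prob}(G)$ that are uniformly almost equivariant for any given finite subset of $G$. Extend $\eta$ affinely to $\mathrm{Prob}(\bar H)$, and put $\mu(ah)=\eta(\zeta(h)/\|\zeta(h)\|_1)$ for $a\in A$ and $h\ne e$. This proves the first assertion. For the second, use $\mu\otimes\mu$. $\square$

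The next result allows finite conjugation orbits in place of commutation. The vectors in its proof are modelled on weak compactness ([OP10]).

**2.3 Proposition.** *Let $\Gamma$ be bi-exact relative to normal subgroups $\Gamma_1,\dots,\Gamma_r$, and let $M=L(\Gamma)$. Let $\mathcal Y,\mathcal V\subset\mathcal U(M)$ be countable subgroups such that $\mathcal V$ normalizes $\mathcal Y$ with finite orbits. Assume that $\mathcal V$ is non-amenable and that $\tau(u)=0$ for all $u\in\mathcal V\setminus\{1\}$.*

*Then, for every non-zero projection $z\in M$ commuting with $\mathcal Y$ and $\mathcal V$, there is $i$ such that $\mathcal Y''z\prec L(\Gamma_i)$.*

*Proof.* Suppose not, and let $e_i$ be the projection of $\ell^2\Gamma$ onto $\ell^2\Gamma_i$. Then $\mathcal Y$, acting by conjugation, has no non-zero invariant vector in $zL^2\langle M,e_i\rangle z$.

Choose a symmetric, $\mathcal V$-invariant probability measure $m$ on $\mathcal Y$ with full support, and put $m_n=m^{*2n}$. By the spectral theorem,
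$$\sum_{y\in\mathcal Y}m_n(y)\,yze_izy^*\to0\quad\text{in }L^2\langle M,e_i\rangle.$$
Pair this with $u_ge_iu_g^*$, for $g\in\Gamma$. We find that the unit vectors
$$\xi_n=\tau(z)^{-1/2}\sum_{y\in\mathcal Y}m_n(y)^{1/2}\,yz\otimes\delta_y\in\ell^2\Gamma\otimes\ell^2\mathcal Y$$
are asymptotically orthogonal to $\ell^2F\otimes\ell^2\mathcal Y$ for every small set $F$.

Let $\varphi$ be an ultrafilter limit of the vector states given by $\xi_n$, viewed on the algebraic tensor product $M\odot JMJ\odot\mathbb B(\ell^2\mathcal Y)$. Its restrictions to $M$ and $JMJ$ are both given by $\tau(z\,\cdot)/\tau(z)$. By the Cauchy–Schwarz inequality, $\varphi$ is normal in each of the first two variables.

We claim that $\varphi$ is bounded for the minimal tensor norm. Given $\mu$ as in Definition 2.1, define an isometry $V:\ell^2\Gamma\to\ell^2\Gamma\otimes\ell^2\Gamma$ by
$$V\delta_x=\sum_g\mu(x)(g)^{1/2}\,\delta_g\otimes\delta_{g^{-1}x}.$$
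For $s,t^{-1}\in E$, the operator $Vu_sJu_tJ-(u_s\otimes Ju_tJ)V$ sends the vectors $\delta_x$ to pairwise orthogonal vectors. These have norm at most $\varepsilon^{1/2}$ for $x$ outside a small set. Letting $\varepsilon\to0$ proves the claim on $C_r^*(\Gamma)\odot JC_r^*(\Gamma)J\odot\mathbb B(\ell^2\mathcal Y)$.

Since $C_r^*(\Gamma)$ is exact, it is locally reflexive. So the inclusion into $M$ of any finite dimensional operator system is a point-ultraweak limit of complete contractions into $C_r^*(\Gamma)$. Applying this in each of the first two variables proves the claim.

Let $\rho$ be the conjugation representation of $\mathcal V$ on $\ell^2\mathcal Y$. For $u\in\mathcal V$, the vector $\xi_n$ is fixed by $uJuJ\otimes\rho(u)$. So, for every finite $T\subset\mathcal V$,
$$|T|\le\Big\|\sum_{u\in T}u\otimes JuJ\otimes\rho(u)\Big\|_{\min}=\Big\|\sum_{u\in T}\lambda_{\mathcal V}(u)\Big\|.$$
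The equality follows from the trace assumption and Fell absorption. By Kesten's criterion $\mathcal V$ is amenable, a contradiction. $\square$

## §3. Isomorphism rigidity

The use of non-mixing shapes in the next proof goes back to Kitchens and Schmidt ([KS00]). We need a version that makes no assumption on the second module.

Note that $\Lambda$ acts freely on $A_S\setminus\{0\}$. Indeed, each $A_p$ is an integral domain in which $x$ and $1+x$ are multiplicatively independent. So the dual action is mixing.

**3.1 Proposition.** *Let $Z$ be a $\Lambda$-module. If the measure preserving actions $\Lambda\curvearrowright\widehat Z$ and $\Lambda\curvearrowright\widehat{A_S}$ are isomorphic, then $Z\cong A_S$ as $\Lambda$-modules.*

*Proof.* Let $\alpha:L(A_S)\to L(Z)$ be an equivariant, trace preserving isomorphism. Denote the action on $L(Z)$ by $\sigma$, and put $s=(1,0)$ and $t=(0,1)$.

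Fix $p\in S$ and $a\in A_p$, and let $f=\alpha(u_a)$. For $q=p^n$ we have $(1+x)^qa=a+x^qa$. Therefore
$$f\,\sigma_{qs}(f)\,\sigma_{qt}(f^*)=1.\tag{3.a}$$
Fix a free ultrafilter on the powers of $p$, and define
$$T(f_1,f_2,f_3)=\lim_q\tau\big(f_1\,\sigma_{qs}(f_2)\,\sigma_{qt}(f_3)\big).$$
On triples of group elements, $T$ is the indicator function of the subgroup $E\subset Z^3$ of those $(c_1,c_2,c_3)$ that satisfy $c_1+(qs)\cdot c_2+(qt)\cdot c_3=0$ for ultrafilter-most $q$.

By mixing, the non-zero elements of $Z$ have trivial stabilizers. Suppose that one coordinate of an element of $E$ vanishes. Comparing two values of $q$ shows that the other two coordinates vanish as well. Thus each coordinate projection is injective on $E$. Hölder's inequality gives
$$|T(f_1,f_2,f_3)|\le\|\hat f_1\|_{\ell^3}\|\hat f_2\|_{\ell^3}\|\hat f_3\|_{\ell^3}$$
whenever the Fourier transforms $\hat f_i$ are finitely supported. Both sides are $\|\cdot\|_2$-continuous on bounded sets, so the inequality holds on all of $L(Z)$.

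By (3.a), $1\le\|\hat f\|_{\ell^3}^3\le\|\hat f\|_{\ell^\infty}$. Since $\|\hat f\|_{\ell^2}=1$, the unitary $f$ is a scalar multiple of a group element.

The subgroups $A_p$ generate $A_S$. Hence there is an injective module map $\gamma:A_S\to Z$ with $\alpha(u_a)\in\mathbb Tv_{\gamma(a)}$ for all $a\in A_S$. It is onto because $\alpha$ is onto. $\square$

## §4. Group factors and diagonal products

For a group $E$ with a surjection onto $\Lambda$, let $E\times_\Lambda H$ be the group of pairs in $E\times H$ that have the same image in $\Lambda$. For example, $(A\rtimes\Lambda)\times_\Lambda H=A\rtimes H$.

**4.1 Theorem.** *Let $A\ne0$ be a $\Lambda$-module such that $\Lambda$ acts freely on $A\setminus\{0\}$, and let $G=A\rtimes H$. Then $G$ is ICC, and for every group $K$ the following are equivalent:*

*(i) $L(K)\cong L(G)$.*

*(ii) $K\cong E\times_\Lambda H$ for some extension $0\to Z\to E\to\Lambda\to0$ such that $Z$ is abelian and the measure preserving actions $\Lambda\curvearrowright\widehat Z$ and $\Lambda\curvearrowright\widehat A$ are isomorphic.*

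*Proof.* Put
$$M=L(G),\qquad B=L(A),\qquad N=L(W),\qquad D=L(A\times W)=B\bar\otimes N.$$
Denote by $u_g$ the canonical unitaries, and extend $\pi$ to $G$. The subalgebras $B$, $N$ and $D$ are regular in $M$.

By (1.a), $vC_G(W)=A$. Hence $N'\cap M=B$. Since the non-zero elements of $A$ have infinite orbits, $G$ is ICC. For $0\ne\lambda\in\Lambda$, the group $(\lambda-1)A$ is infinite. So $\Lambda\curvearrowright\widehat A$ is free, and $B'\cap M=D$.

Assume (ii). The 2-cocycle of the extension becomes a coboundary in $\mathcal U(L(Z))$, because the action on $\widehat Z$ is free and has a hyperfinite orbit relation ([OW80], [FM77]). Thus there is an isomorphism $L(E)\cong L(A\rtimes\Lambda)$ preserving the $\Lambda$-gradings. Inside $L(E)\bar\otimes L(H)$, the algebra $L(E\times_\Lambda H)$ is generated by the elements $x\otimes u_h$ with $x$ of degree $\pi(h)$. This proves (i).

For the converse, write $M=L(K)$ with canonical unitaries $v_k$. Then $K$ is ICC. We record a consequence of Section 2:

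**(4.a)** *If $Y\le K$ is normalized, with finite orbits, by a non-amenable subgroup of $K$, then $L(Y)\ll B$ and $Y$ is virtually abelian.*

Indeed, Lemma 2.2, Proposition 2.3 and 1.2(b) give $L(Y)\ll B$. Every direct summand of $L(Y)$ then has a non-zero abelian corner, so $L(Y)$ is of type I.

*Step 1. There is an abelian subgroup $\Theta\le K$ such that $K$ commensurates $\Sigma=C_K(\Theta)$, and*
$$B\ll L(\Theta),\qquad N\prec L(\Sigma),\qquad L(\Sigma)\ll D.$$

Let $\Delta$ be the comultiplication associated with $K$. Apply Proposition 2.3 in $L(G\times G)$ to the commuting groups $\{\Delta(u_a)\}_{a\in A}$ and $\{\Delta(u_w)\}_{w\in W}$. It gives $\Delta(B)\prec M\bar\otimes B$ or $\Delta(B)\prec B\bar\otimes M$. Since $\Delta$ is invariant under the flip, the first relation holds.

Theorem 1.2.3 and 1.2(f) now give a subgroup $\Theta_0\le K$ with $B\prec L(\Theta_0)$ and $N\prec L(C_K(\Theta_0))$. In particular, $C_K(\Theta_0)$ is non-amenable. By (4.a), $\Theta_0$ has an abelian subgroup $\Theta$ of finite index, and $L(\Theta)\ll B$.

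We still have $B\prec L(\Theta)$ and $N\prec L(\Sigma)$. Lemma 1.2.2 gives $B\ll L(\Theta)$. Since $\Theta\subset\Sigma$, Lemma 1.2.1 gives $D\prec L(\Sigma)$.

Let $z\in L(\Sigma)'\cap M$ be a non-zero projection. Then $B\prec L(\Theta)z$. As $L(\Sigma)z$ commutes with $L(\Theta)z$, fact 1.2(d) gives $L(\Sigma)z\prec D$. Thus $L(\Sigma)\ll D$ by 1.2(b). Finally, Lemma 1.2.2 shows that $K$ commensurates $\Sigma$.

*Step 2. There is an abelian normal subgroup $Z$ of $K$ containing $\Theta$ such that $K_1=C_K(Z)$ has finite index in $\Sigma$.*

Put $Y=vC_K(\Sigma)$. It contains $\Theta$, and it is normal because $K$ commensurates $\Sigma$. By (4.a), $L(Y)\ll B\ll L(\Theta)$. So $[Y:\Theta]<\infty$ by 1.2(c).

Let $Z=FC(Y)$. This is a normal subgroup of $K$ containing $\Theta$. Its center has finite index, so $[Z,Z]$ is a finite normal subgroup of $K$. Hence $Z$ is abelian.

The group $\Sigma$ fixes $\Theta$ pointwise and has finite orbits on $Z$, and $Z/\Theta$ is finite. Therefore $K_1$ has finite index in $\Sigma$. It follows that
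$$B\ll L(Z),\qquad N\prec L(K_1),\qquad L(K_1)\ll D.\tag{4.b}$$

*Step 3. The group $K_1/Z$ has property (T).*

Put $R=L(K_1)$. Since $N\prec R$, there is a copy $N_1\subset pRp$ of a corner of $N$ with $N\prec N_1$. Let $Q=N_1\vee L(Z)p$. As $L(Z)$ is central in $R$, (4.b) gives $B\ll Q$. By Lemma 1.2.1, there is $0\ne y\in\mathcal I(D,Q)$.

Since $\mathcal I(R,D)$ is dense and $E_R(y^*y)\ne0$, we can choose $x\in\mathcal I(R,D)$ with $a=E_R(xy)\ne0$. By 1.2(a), there are $a_1,\dots,a_r\in R$ such that
$$Ra\subset a_1Q+\dots+a_rQ.\tag{4.c}$$

Suppose that $K_1/Z$ does not have property (T). Take a representation $(\rho,\mathcal H_\rho)$ of it with almost invariant unit vectors $\xi_n$ and no non-zero finite dimensional subrepresentation. Make $\mathcal H_\rho\otimes L^2(R)$ into an $R$-bimodule by
$$v_k(\xi\otimes b)v_l=\rho(k)\xi\otimes v_kbv_l.$$
The vectors $\xi_n\otimes p$ are almost central for $N_1$ and central for $L(Z)p$.

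Let $\eta_n$ be the projection of $\xi_n\otimes p$ onto the $N_1$-central vectors. It is $Q$-central. Since $N_1$ has property (T), $\|\eta_n-\xi_n\otimes p\|\to0$. Hence $a\eta_n\ne0$ for large $n$.

By (4.c), $Ra\eta_nR\subset\sum_ia_i\eta_nR$. So the bimodule generated by $a\eta_n$ has finite right dimension. Its projection lies in $\mathbb B(\mathcal H_\rho)\bar\otimes R$, has finite trace, and commutes with every $\rho(k)\otimes v_k$. Applying $\mathrm{id}\otimes\tau$ gives a non-zero trace class operator commuting with $\rho$. This contradicts the choice of $\rho$.

*Step 4. The normal subgroup $W_1=[K_1,K_1]$ of $K$ is ICC, and $P=L(W_1)$ satisfies $P\ll N$ and $N\ll P$.*

By Step 3, every solvable quotient of $K_1/Z$ is finite. Hence $ZW_1$ has finite index in $K_1$, and the center of $K_1/[W_1,W_1]$ has finite index. By Schur's theorem, $W_1$ has finite abelianization. It is a central extension of a finite index subgroup of $K_1/Z$, so it has property (T).

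Since $G/W$ and $K_1/W_1$ are amenable, 1.2(f) gives $P\prec N$ and $N\prec P$. Both algebras are regular, so $P\ll N$ and $N\ll P$. In particular, $W_1$ is non-amenable.

Put $Z_1=vC_K(W_1)$, a normal subgroup containing $Z$. By (4.a) and (4.b), $L(Z_1)\ll B\ll L(Z)$. Thus $[Z_1:Z]<\infty$.

The group $FC(W_1)=Z_1\cap W_1$ satisfies $L(FC(W_1))\ll B$ and $L(FC(W_1))\ll N$. It is finite by 1.2(e), and hence trivial. So $W_1$ is ICC. The normal subgroups $Z_1$ and $W_1$ intersect trivially, so they commute. Therefore
$$Z_1=C_K(W_1),\qquad P'\cap M=L(Z_1).$$

We will also need the equality
$$Z_1\cap K_1=Z.\tag{4.d}$$
An element of $Z_1\cap K_1$ centralizes $ZW_1$, which has finite index in $\Sigma$, so it lies in $Y$. It also centralizes $Z$, which has finite index in $Y$. So it lies in $FC(Y)=Z$.

*Step 5. We construct a surjective homomorphism $\chi:K\to\Lambda$ and compare $L(\ker\chi)$ with $D$.*

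Consider $L^2(M)$ as a $P$-$N$-bimodule. By Step 4, it is spanned by sub-bimodules of finite right dimension, and also by sub-bimodules of finite left dimension. Projecting these in turn into a given non-zero sub-bimodule produces a non-zero bifinite one. Hence $L^2(M)$ is a direct sum of irreducible bifinite bimodules.

Let $\Xi$ be the set of its isotypic components. Left multiplication by the $v_k$ and right multiplication by the $u_g$ give commuting actions of $K/(Z_1W_1)$ and $\Lambda$ on $\Xi$.

These two groups embed in $\mathrm{Out}(P)$ and $\mathrm{Out}(N)$ respectively, because $P'\cap M=L(Z_1)$ and $N'\cap M=B$. An irreducible bifinite bimodule $\mathcal K$ has finite stabilizer in $\mathrm{Out}(N)$, since each element of the stabilizer gives a summand of $\overline{\mathcal K}\otimes_P\mathcal K$. The same holds for $\mathrm{Out}(P)$. As $\Lambda$ is torsion-free, it acts freely on $\Xi$.

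The sum of the components in a $\Lambda$-orbit is a right $M$-module, so it equals $zL^2(M)$ for a projection $z\in M$. Distinct orbits give orthogonal projections, and $K$ permutes them by conjugation. Each of them therefore commutes with a finite index subgroup of $K$. Since $K$ is ICC, $z=1$. So $\Lambda$ acts transitively on $\Xi$. By symmetry, so does $K$.

We can therefore label the components as $(\mathcal H_\lambda)_{\lambda\in\Lambda}$ so that
$$\mathcal H_\lambda u_g=\mathcal H_{\lambda+\pi(g)},\qquad v_k\mathcal H_\lambda=\mathcal H_{\lambda+\chi(k)},\tag{4.e}$$
where $\chi:K\to\Lambda$ is a surjective homomorphism. Put $K_0=\ker\chi$. It contains $Z_1W_1$ with finite index, and hence contains $ZW_1$ with finite index. Since $\Lambda$ is torsion-free, $K_1\subset K_0$.

By (4.e), $L(K_0)$ acts faithfully on $\mathcal H_0$ on the left, and $D$ acts faithfully on the right. We claim that $L(K_0)$ is the whole commutant of $D$. Let $T$ be an operator in that commutant. The formula $\eta u_g\mapsto(T\eta)u_g$ extends $T$ to a bounded operator on $L^2(M)$ that commutes with the right action of $M$. This extension is an element of $M$ preserving every $\mathcal H_\lambda$. It is therefore fixed by the dual action of $\widehat\Lambda$ associated with $\chi$, and lies in $L(K_0)$.

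The claim gives an isomorphism $\alpha$ from the center of $L(K_0)$ onto $B$, defined by $c\eta=\eta\alpha(c)$ for $\eta\in\mathcal H_0$. If $\chi(k)=\pi(g)$, then $v_k^*\mathcal H_0u_g=\mathcal H_0$. Hence
$$\alpha(v_kcv_k^*)=u_g\alpha(c)u_g^*.\tag{4.f}$$
By ergodicity of $\Lambda\curvearrowright\widehat A$, the map $\alpha$ preserves the trace.

Let $t:\widehat A\to(0,\infty]$ be the center-valued dimension of $\mathcal H_0$ over $D$. The factors in the central decomposition of $L(K_0)$ are then the amplifications $N^{t(x)}$. We compute the integral of $t$ by comparing fundamental domains, as in [IPR24].

Let $e_\lambda,f_\lambda\in\langle M,e_D\rangle$ be the projections onto $\mathcal H_\lambda$ and $\ell^2(\pi^{-1}(\lambda))$. Conjugation by right multiplication with $u_g$ preserves Tr and shifts both families by $\pi(g)$. Therefore
$$\int t=\mathrm{Tr}(e_0)=\sum_\lambda\mathrm{Tr}(e_0f_\lambda)=\sum_\lambda\mathrm{Tr}(e_{-\lambda}f_0)=\mathrm{Tr}(f_0)=1.\tag{4.g}$$

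*Step 6. We have $K_0=Z\times W_1$.*

Put $W_2=K_1/Z$. If $kZ\in FC(W_2)$, then $k$ centralizes a finite index subgroup of $W_1$, because $W_1\cap Z$ is trivial. By (4.d), $k\in Z$. So $W_2$ is ICC.

Since $Z\cap[K_1,K_1]$ is trivial, every character of $Z$ extends to $K_1$. A Borel choice of extensions gives an isomorphism $L(K_1)\cong L(Z)\bar\otimes L(W_2)$ that is the identity on $L(Z)$.

The finite group $F=K_0/K_1$ acts faithfully on $Z$. We claim that it acts essentially freely on $\widehat Z$. An element $k\in K_0$ fixes a set of positive measure exactly when $[k,Z]$ is finite. There are only finitely many subgroups $[k,Z]$ with $k\in K_0$, and $K$ permutes them. The finite ones therefore generate a finite normal subgroup of $K$. This subgroup is trivial, which proves the claim.

Cutting by a fundamental domain for $F$, we find that the factors in the central decomposition of $L(K_0)$ are isomorphic to $L(W_2)^{|F|}$. Thus
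$$L(W_2)\cong N^{t(x)/|F|}\quad\text{for almost every }x.$$
By Theorem 1.3.1, $W_2\cong W$ and $t=|F|$ almost everywhere. By (4.g), $F$ is trivial.

So $K_0=K_1$. Since $W_2$ is perfect, $K_1=Z\times W_1$. Also, $Z_1=Z$ by (4.d).

*Step 7. We prove (ii).*

The center of $L(K_0)$ is now $L(Z)$. By (4.f), the actions $\Lambda\curvearrowright\widehat Z$ and $\Lambda\curvearrowright\widehat A$ are isomorphic, where $\Lambda$ acts on $Z$ through $\chi$.

Write $\mathcal H_0=\mathcal K\otimes\mathcal L$, where $\mathcal K$ is an irreducible $P$-$N$-bimodule and $\mathcal L$ is the multiplicity space. Both $L(Z)$ and $B$ act only on $\mathcal L$. If $T$ commutes with the right action of $N$ on $\mathcal K$, then $T\otimes1$ commutes with $D$. By Step 5, it belongs to $L(K_0)=P\bar\otimes L(Z)$. So $T\in P$.

Thus $\mathcal K$ implements an isomorphism between $P$ and an amplification of $N$. Apply Theorem 1.3.1, recalling that $W$ is perfect. We obtain a group isomorphism $\delta:W\to W_1$ such that $\mathcal K$ is generated by a vector $\eta$ with $v_{\delta(w)}\eta=\eta u_w$ for all $w\in W$.

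Let $k\in K$ and $h\in H$ satisfy $\chi(k)=\pi(h)$. By (4.e), the bimodules $v_k\mathcal K$ and $\mathcal Ku_h$ are isomorphic. So $\delta^{-1}\circ\mathrm{Ad}(k)\circ\delta$ and $\mathrm{Ad}(h)$ agree in $\mathrm{Out}(N)$. Since $W$ is ICC, they agree in $\mathrm{Out}(W)$.

By (1.a), $H$ embeds in $\mathrm{Aut}(W)$. Hence there is a homomorphism $\psi:K\to H$ with
$$\delta^{-1}\circ\mathrm{Ad}(k)\circ\delta=\mathrm{Ad}(\psi(k)),\qquad\pi\circ\psi=\chi.$$
It is trivial on $Z$ and equals $\delta^{-1}$ on $W_1$.

Put $E=K/W_1$, an extension of $\Lambda$ by $Z$. The homomorphism $k\mapsto(kW_1,\psi(k))$ maps $K$ into $E\times_\Lambda H$. It maps $Z\times W_1$ bijectively onto $Z\times W$ and induces the identity on $\Lambda$. So it is an isomorphism. $\square$

## §5. Proof of the main result

Theorem 4.1 applies to $A=A_S$, so $G_S$ is ICC. Suppose that $L(K)\cong L(G_S)$. By Theorem 4.1 and Proposition 3.1, $K\cong E\times_\Lambda H$, where $E$ is an extension of $\Lambda$ by the module $A_S$.

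Let $s,t\in E$ be lifts of $(1,0)$ and $(0,1)$, and let $c=sts^{-1}t^{-1}\in A_S$. Replacing $s$ by $as$, with $a\in A_S$, changes this commutator to
$$c+a-(1+x)a=c-xa.$$
Taking $a=x^{-1}c$ gives commuting lifts. So $E\cong A_S\rtimes\Lambda$, and $K\cong G_S$.

The action $\Lambda\curvearrowright\widehat{A_S}$ is free. By the Rokhlin lemma, it has an asymptotically invariant sequence of sets $X_n$ of measure $1/2$. The unitaries $2\cdot1_{X_n}-1\in L(A_S)$ have trace zero. They commute with $L(A_S\times W)$ and asymptotically commute with every $u_g$. So $L(G_S)$ has property Gamma.

The amenable radical of $G_S$ is $A_S\times\Omega$, and its torsion subgroup is $A_S$. Hence $G_S$ determines $S$. Finally, each $A_p$ is a cyclic $\Lambda$-module, so $G_S$ is finitely generated when $S$ is finite. $\square$

**5.1 Final remarks.** (1) By Effros' theorem ([Ef75]), the groups $G_S$ are inner amenable. Their factors are not McDuff. Indeed, by property (T) of $W$, every central sequence lies asymptotically in the abelian algebra $L(W)'\cap L(G_S)=L(A_S)$.

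(2) The choice of module is essential. Consider Bernoulli actions, as in [Io09]. For a non-trivial finite abelian group $F$, let $G(F)=(\bigoplus_\Lambda F)\rtimes H$. By the isomorphism theorem for Bernoulli shifts ([OW87]) and Theorem 4.1, the factor $L(G(F))$ depends only on $|F|$. Thus $G(\mathbb Z/4)$ and $G(\mathbb Z/2\times\mathbb Z/2)$ are non-isomorphic groups with the same factor.
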